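\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\K{{\mathbb K}}
\def\FF{{\mathcal F}}
\def\UU{{\mathcal U}}
\def\jsr{\varrho}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Irrational extremal frequencies are rare}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every tuple of real or complex matrices, of any size, the
products that grow at the rate of the joint spectral radius use each
matrix with a fixed rational frequency. For \emph{every} tuple, the
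devil's staircase obtained by rescaling one of the matrices is complete,
and its exceptional set has Hausdorff dimension zero.
\end{abstract}

\maketitle

\section*{Introduction}

The joint spectral radius was introduced by G.-C. Rota and G. Strang
\cite{RS} in 1960. Let $\K$ be $\R$ or $\C$, let $d\ge1$ and $N\ge2$, and
let $A=(A_1,\dots,A_N)$ be a tuple in $M_d(\K)^N$. For a word
$w=w_1\dots w_n$ in the letters $1,\dots,N$, write $|w|=n$ and
$A_w=A_{w_n}\cdots A_{w_1}$. The joint spectral radius of $A$ is
\[
\jsr(A)=\lim_{n\to\infty}\ \max_{|w|=n}\|A_w\|^{1/n}.
\]
M. Berger and Y. Wang \cite{BW} showed that
$\jsr(A)=\sup_w\rho(A_w)^{1/|w|}$, where $\rho$ is the spectral radius.
J. Lagarias and Y. Wang \cite{LW} conjectured that this supremum is always
attained. When it is, $A$ is said to have the \emph{finiteness property}.

The conjecture was disproved by T. Bousch and J. Mairesse \cite{BM}, and
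more counterexamples were found in \cite{BTV,Ko,HMST,MS,JP}. All of these
come from one construction. One fixes a suitable pair of $2\times2$
matrices and multiplies one of them by a scalar $\alpha$. The frequency with
which this matrix occurs in the fastest growing products is a monotone
function of $\alpha$, called the \emph{devil's staircase} of the pair, and
the finiteness property fails where this function is irrational.
M. Maesumi \cite{Ma} conjectured that the counterexamples have Lebesgue
measure zero (see also \cite{BL}). So it is natural to ask whether
irrational frequencies can occur on a set of positive measure, and in
particular whether such a staircase must be \emph{complete}, that is,
whether its rational steps fill almost all of the parameter line.
I. Morris and N. Sidorov \cite{MS} proved completeness, with an exceptional
set of Hausdorff dimension zero, for a class of $2\times2$ pairs whose
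optimal sequences are Sturmian. In this paper we answer both questions for
arbitrary matrices.

Let $T$ be the shift on $\{1,\dots,N\}^{\N}$. For a $T$-invariant
probability measure $\mu$ put
\[
L(A,\mu)=\lim_{n\to\infty}\frac1n\int\log\|A_{x_1\dots x_n}\|\,d\mu(x),
\qquad
\varphi(\mu)=(\mu[1],\dots,\mu[N]),
\]
where $[i]=\{x:x_1=i\}$. The measure $\mu$ is \emph{maximizing} if
$L(A,\mu)=\log\jsr(A)$, and then we call $\varphi(\mu)$ an
\emph{extremal frequency vector} of $A$. The finiteness property means that
some maximizing measure is carried by a periodic orbit.

\begin{Def}
A tuple $A$ with $\jsr(A)>0$ is \emph{locked} at $q\in\Q^N$ if
\[
\log\jsr(e^{t_1}A_1,\dots,e^{t_N}A_N)=\log\jsr(A)+q\cdot t
\]
for all $t$ in a neighbourhood of $0\in\R^N$.
\end{Def}

If $A$ is locked at $q$, then $q$ is its only extremal frequency vector
(Lemma~\ref{subdiff}). Our first result concerns the whole space of tuples.
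Let $D$ be the real dimension of $M_d(\K)^N$.

\begin{Main}\label{thmA}
Lebesgue almost every tuple in $M_d(\K)^N$ is locked. Moreover, the set of
tuples which have no rational extremal frequency vector has Hausdorff
dimension at most $D-1$.
\end{Main}

We stress that Theorem~\ref{thmA} falls short of Maesumi's conjecture. A
non-periodic measure can have rational letter frequencies, as the
Thue--Morse measure does, and nothing below prevents such a measure from
being maximizing. What the theorem shows is that the mechanism behind the
counterexamples cited above is confined, in every dimension, to a set of
codimension one.

\subsection{A second description of locked tuples.}
Let $\nu(w)\in\Z^N$ be the vector which counts the occurrences of each
letter in $w$. For an irreducible tuple, being locked at $q$ turns out to be
equivalent to an exponential penalty on products whose letter counts differ
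from $|w|q$ (Proposition~\ref{penalty}). Recall that a subshift $X$ is
\emph{totally minimal} if $T^b$ is minimal on $X$ for every $b\ge1$.
Aperiodic Sturmian subshifts and minimal weakly mixing subshifts are
examples.

\begin{MainCor}\label{corB}
For almost every $A\in M_d(\K)^N$ there are $q\in\Q^N$ and $C,\delta>0$
such that
\begin{equation}\label{pen}
\|A_w\|\le C\,\jsr(A)^{|w|}
\exp\bigl(-\delta\,\bigl\|\nu(w)-|w|q\bigr\|_\infty\bigr)
\qquad\text{for every word } w.
\end{equation}
In particular, every sequence $x$ with
$\|A_{x_1\dots x_n}\|^{1/n}\to\jsr(A)$ has letter frequencies $q$.
Furthermore, no infinite totally minimal subshift carries a maximizing
measure of $A$.
\end{MainCor}

\subsection{Families of weights.}
The measure statement in Theorem~\ref{thmA} comes from a result on slices,
which holds for every tuple. No positivity, invertibility, irreducibility or
domination is assumed.

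\begin{Main}\label{thmC}
Let $A\in M_d(\C)^N$ with $\jsr(A)>0$. Let $p\ge1$ and
$k_1,\dots,k_N\in\Z^p$, and put
\[
P(t)=\log\jsr(e^{k_1\cdot t}A_1,\dots,e^{k_N\cdot t}A_N),
\qquad t\in\R^p.
\]
There is a closed set $E\subset\R^p$ of Hausdorff dimension at most $p-1$
such that, near each point outside $E$, the function $P$ is affine and its
gradient lies in $\Q^p$.
\end{Main}

\begin{Rem}\label{staircase}
Take $p=1$, $k_1=1$ and $k_2=\dots=k_N=0$. A maximizing measure $\mu$ at the
parameter $t$ gives a supporting line of $P$ at $t$ with slope $\mu[1]$.
So, outside a closed subset of $(0,\infty)$ of Hausdorff dimension zero, the
extremal frequency of the first letter for
$(\alpha A_1,A_2,\dots,A_N)$ is unique, rational and locally constant in
$\alpha$. This is the completeness of the staircase.

A Sturmian measure with rational frequency is periodic. Hence, whenever all
the pairs $(\alpha A_1,A_2)$ have a Sturmian maximizing measure, as in the
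open set of pairs studied in \cite{JP}, the finiteness property fails only
for a set of $\alpha$ of Hausdorff dimension zero. That set can be
uncountable \cite{BM,JP}.
\end{Rem}

\begin{Rem}
Theorem~\ref{thmC} also covers products constrained by a finite directed
graph, with a matrix $A_e$ on each edge $e$. If $e$ goes from $i$ to $j$,
replace $A_e$ by $E_{ji}\otimes A_e$, where $E_{ji}$ is a matrix unit. The
new products vanish unless the word is a path, and along paths they have the
same Euclidean operator norm as before.
\end{Rem}

\begin{proof}[Proof that Theorem~\ref{thmC} implies the first assertion of
Theorem~\ref{thmA}]
The function $\jsr$ is continuous \cite{W}, so the locked tuples form a
Borel set: it is a countable union, over $q$ and over the size of the
neighbourhood, of relatively closed subsets of $\{\jsr>0\}$. Almost every
tuple consists of invertible matrices, and such a tuple has $\jsr>0$. Use
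polar coordinates $A_i=e^{t_i}B_i$, with $B_i$ in the Euclidean unit sphere
of $M_d(\K)$. Fix invertible $B_1,\dots,B_N$ and apply Theorem~\ref{thmC}
with $p=N$ and with $k_1,\dots,k_N$ the standard basis. It shows that $A$ is
locked for almost every $t\in\R^N$. Fubini's theorem finishes the proof.
\end{proof}

The one deep ingredient is a theorem of Morris \cite{M1} on the speed of
convergence in the Berger--Wang formula, which builds on the closing lemma
of X. Bressaud and A. Quas \cite{BQ}. We combine it with a covering argument
of the kind used to show that the Liouville numbers have dimension zero.
The closest earlier result is \cite{MS}, where the steps of the staircase
are studied through the combinatorics of Sturmian words. Our argument needs
no information on the optimal words. The analogous question for twist maps
is Aubry's completeness conjecture; see T. Shi and J. Xue \cite{SX} for the
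uniformly hyperbolic case.

\section{Notation and outline of the proof}\label{outline}

We use the variational principle
\begin{equation}\label{vp}
\log\jsr(A)=\max_\mu L(A,\mu),
\end{equation}
for which see \cite{M2}. For any operator norm, the limit defining
$L(A,\mu)$ is also an infimum, by subadditivity. So $L(A,\cdot)$ is upper
semicontinuous, with values in $[-\infty,\infty)$. It is also affine.

Given $k_1,\dots,k_N\in\Z^p$ and $t\in\R^p$, write
$A^t=(e^{k_1\cdot t}A_1,\dots,e^{k_N\cdot t}A_N)$. For a word $w$ put
$k(w)=k_{w_1}+\dots+k_{w_{|w|}}$, so that $A^t_w=e^{k(w)\cdot t}A_w$. By
\eqref{vp},
\begin{equation}\label{sup}
P(t)=\log\jsr(A^t)
=\max_\mu\Bigl(L(A,\mu)+\sum_{i=1}^N\mu[i]\,k_i\cdot t\Bigr).
\end{equation}
If $\jsr(A)>0$, it follows that $P$ is finite, convex and Lipschitz. By
\emph{standard weights} we mean that $p=N$ and that $k_1,\dots,k_N$ is the
standard basis. In that case $k(w)=\nu(w)$.

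\begin{Lem}\label{subdiff}
Let $\jsr(A)>0$ and take standard weights. The set $\FF(A)$ of extremal
frequency vectors of $A$ is the set of subgradients of $P$ at $0$.
\end{Lem}

\begin{proof}
If $\mu$ is maximizing, then $P(t)\ge P(0)+\varphi(\mu)\cdot t$ by
\eqref{sup}. So $\varphi(\mu)$ is a subgradient.

Conversely, let $q$ be a subgradient at $0$ and let $v\in\R^N$. Choose
$\mu_j$ attaining the maximum in \eqref{sup} at $t=v/j$. Then
\[
L(A,\mu_j)+\tfrac1j\,v\cdot\varphi(\mu_j)=P(v/j)\ge P(0)+\tfrac1j\,v\cdot q,
\qquad L(A,\mu_j)\le P(0).
\]
Hence $v\cdot\varphi(\mu_j)\ge v\cdot q$ and $L(A,\mu_j)\to P(0)$. By upper
semicontinuity, a weak limit point $\mu$ of the $\mu_j$ is maximizing, and
$v\cdot\varphi(\mu)\ge v\cdot q$. The set $\FF(A)$ is compact and convex,
and we have shown that no linear functional separates $q$ from it. Thus
$q\in\FF(A)$.
\end{proof}

The proof of Theorem~\ref{thmC} runs as follows. Each word $w$ gives an
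affine minorant of $P$ with slope $k(w)/|w|$. There are exponentially many
words of length at most $n$, but they have only polynomially many slopes,
and two different slopes are at least $n^{-2}$ apart. We therefore keep one
affine function for each slope, namely the highest minorant with that slope.
By Morris's theorem, at any given parameter one of these functions comes
within $n^{-r}$ of $P$, for arbitrarily large $r$. Two of them can do so
simultaneously only near the hyperplane where they cross. If the parameter
eventually avoids these thin slabs, the nearly optimal slope stops changing
with $n$, and is then exactly optimal. The parameters lying in infinitely
many slabs form a set of codimension one.

\section{Approximation by rational slopes}\label{approx}

We begin by stating the results quoted from the literature. The first is the
main theorem of \cite{M1}.

\begin{Thm}[Morris]\label{morris}
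Let $A$ be a finite tuple of complex $d\times d$ matrices. For every
$r\in\N$ there is a constant $C=C(A,r)$ such that, for all $n\ge1$,
\[
0\le\jsr(A)-\max_{1\le|w|\le n}\rho(A_w)^{1/|w|}\le Cn^{-r}.
\]
\end{Thm}

We will not need any uniformity of $C$ in $A$. Recall that a tuple is
\emph{irreducible} if its matrices have no common invariant subspace in
$\K^d$ other than $0$ and $\K^d$. The next two facts can be found in
\cite{W}; the first is classical. They are not used for Theorem~\ref{thmC}.

\begin{Thm}\label{wirth}
\textup{(a)} If $A$ is irreducible, there is a norm on $\K^d$ whose operator
norm satisfies $\|A_i\|\le\jsr(A)$ for all $i$.

\textup{(b) (Wirth)} The function $\jsr$ is locally Lipschitz on the open
set of irreducible tuples.
\end{Thm}

\subsection{The slopes.}
Fix $k_1,\dots,k_N\in\Z^p$ and put
\[
S_n=\{k(w)/|w|:1\le|w|\le n\}\subset\Q^p,\qquad S=\bigcup_{n\ge1}S_n.
\]
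The sets $S_n$ increase with $n$, and $S$ is bounded. The slope $k(w)/|w|$
depends only on $\nu(w)$, so
\begin{equation}\label{count}
\#S_n\le(n+1)^N.
\end{equation}
The coordinates of a point of $S_n$ are fractions with denominators at most
$n$. Hence
\begin{equation}\label{sep}
\|q-q'\|_\infty\ge n^{-2}\qquad\text{for distinct } q,q'\in S_n.
\end{equation}

\subsection{The gap functions.}
Let $\jsr(A)>0$ and let $Q\subset\R^p$ be a closed cube. For $q\in S$ and
$t\in Q$ define
\begin{equation}\label{gap}
\beta(q)=\min_{s\in Q}\bigl(P(s)-q\cdot s\bigr),\qquad
g_q(t)=P(t)-q\cdot t-\beta(q).
\end{equation}
Then $g_q$ is convex and non-negative. It is the gap between $P$ and its
highest affine minorant on $Q$ with slope $q$.

\begin{Lem}\label{fast}
For every $t\in Q$ and $r\in\N$ we have
$\min_{q\in S_n}g_q(t)=O(n^{-r})$ as $n\to\infty$.
\end{Lem}

\begin{proof}
Apply Theorem~\ref{morris} to $A^t$. Since $\jsr(A^t)>0$, we may take
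logarithms. For large $n$ we obtain a word $w$ with $|w|\le n$ such that
\begin{equation}\label{near}
a+q\cdot t\ge P(t)-O(n^{-r}),\qquad\text{where }
a=\frac{\log\rho(A_w)}{|w|},\quad q=\frac{k(w)}{|w|}\in S_n.
\end{equation}
For every $s\in Q$ we have $\rho(A^s_w)^{1/|w|}\le\jsr(A^s)$, that is,
$a+q\cdot s\le P(s)$. Thus $\beta(q)\ge a$, and \eqref{near} gives
$g_q(t)=O(n^{-r})$.
\end{proof}

\section{The covering argument}\label{covering}

For the second assertion of Theorem~\ref{thmA} we need to let the matrices
vary too. Let $Y\subset\R^m$ be a closed cube, with $Y$ a single point if
$m=0$. Let $y\mapsto B(y)$ be a family of tuples with $\jsr(B(y))>0$, and
assume that
\[
P(y,t)=\log\jsr\bigl(B(y)^t\bigr)
\]
is Lipschitz on $Y\times Q$. For each $y$, define $\beta(y,q)$ and
$g_q(y,t)$ by \eqref{gap}. Being a minimum of uniformly Lipschitz functions,
$\beta(y,q)$ is Lipschitz in $y$, with a constant independent of $q$.

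In this section $C$ denotes constants which depend only on the family, on
$Y$ and $Q$, and on $k_1,\dots,k_N$. For $r,n\in\N$ let $Z_n^r$ be the set
of $(y,t)\in Y\times Q$ for which there are two distinct slopes
$q,q'\in S_n$ with
\[
g_q(y,t)\le n^{-r}\qquad\text{and}\qquad g_{q'}(y,t)\le n^{-r}.
\]

\begin{Lem}\label{slabs}
The set $Z_n^r$ can be covered by at most
$Cn^{2N+2}\varepsilon^{-(m+p-1)}$ cubes of side $\varepsilon=n^{-r}$.
\end{Lem}

\begin{proof}
Fix distinct $q,q'\in S_n$. If both gaps lie in $[0,\varepsilon]$, their
difference satisfies
\begin{equation}\label{slab}
\bigl|(q'-q)\cdot t+\beta(y,q')-\beta(y,q)\bigr|\le\varepsilon.
\end{equation}
By \eqref{sep} there is an index $i$ with $|q_i'-q_i|\ge n^{-2}$. Cover the
range of the $m+p-1$ coordinates other than $t_i$ by at most
$C\varepsilon^{-(m+p-1)}$ cubes of side $\varepsilon$.

Let $(y,t)$ and $(\tilde y,\tilde t)$ be two solutions of \eqref{slab} lying
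over the same cube. Since $S$ is bounded and $\beta$ is uniformly Lipschitz
in $y$, subtracting the two relations gives
\[
|q_i'-q_i|\,|t_i-\tilde t_i|\le C\varepsilon .
\]
So over each cube the coordinate $t_i$ is confined to an interval of length
$Cn^2\varepsilon$. The solutions of \eqref{slab} are therefore covered by
$Cn^2\varepsilon^{-(m+p-1)}$ cubes of side $\varepsilon$. By \eqref{count}
there are at most $(n+1)^{2N}$ pairs $q,q'$.
\end{proof}

\begin{Lem}\label{stable}
Let $(y,t)\in Y\times Q$. Suppose that, for some $r\ge1$, the point $(y,t)$
lies in only finitely many of the sets $Z_n^r$. Then $g_q(y,t)=0$ for some
$q\in S$.
\end{Lem}

\begin{proof}
Apply Lemma~\ref{fast} to $B(y)$, with exponent $r+1$. For all large $n$ it
gives a slope $q^{(n)}\in S_n$ with
\[
g_{q^{(n)}}(y,t)\le(n+1)^{-r}.
\]
Both $q^{(n)}$ and $q^{(n+1)}$ belong to $S_{n+1}$, and both have gap at
most $(n+1)^{-r}$. For large $n$ we have $(y,t)\notin Z_{n+1}^r$, so
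$q^{(n)}=q^{(n+1)}$. The sequence is thus eventually equal to one slope
$q\in S$. Letting $n\to\infty$ shows that $g_q(y,t)=0$.
\end{proof}

Together, the two lemmas give the main estimate.

\begin{Prop}\label{dim}
The set
\[
Z=\{(y,t)\in Y\times Q: g_q(y,t)>0\text{ for every } q\in S\}
\]
has Hausdorff dimension at most $m+p-1$.
\end{Prop}

\begin{proof}
Let $s>0$ and choose $r$ with $rs>2N+3$. By Lemma~\ref{stable},
$Z\subset\bigcup_{n\ge n_0}Z_n^r$ for every $n_0$. Use the covers from
Lemma~\ref{slabs}. The sum of the $(m+p-1+s)$-th powers of the side lengths
is at most
\[
C\sum_{n\ge n_0}n^{2N+2-rs},
\]
which tends to $0$ as $n_0\to\infty$. So $Z$ has zero
$(m+p-1+s)$-dimensional Hausdorff measure. Since $s>0$ was arbitrary, the
proposition follows.
\end{proof}

\section{Products of a locked tuple}\label{locked}

In this section we take standard weights.

\begin{Prop}\label{penalty}
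Let $A$ be irreducible with $\jsr(A)>0$, and let $q\in\Q^N$. Then $A$ is
locked at $q$ if and only if \eqref{pen} holds for some $C,\delta>0$.
\end{Prop}

\begin{proof}
Suppose that $A$ is locked at $q$. Choose $\delta>0$ such that
$P(t)=P(0)+q\cdot t$ for each of the $2N$ vectors $t=\pm\delta e_i$. The
corresponding tuples $A^t$ are irreducible. By Theorem~\ref{wirth}(a) and
the equivalence of norms, there is a constant $C$ such that
\[
e^{\nu(w)\cdot t}\|A_w\|=\|A^t_w\|\le Ce^{|w|P(t)}
=C\jsr(A)^{|w|}e^{|w|\,q\cdot t}
\]
for these $t$ and all words $w$. For a given $w$, choose the one with
$(\nu(w)-|w|q)\cdot t=\delta\|\nu(w)-|w|q\|_\infty$. This gives \eqref{pen}.

Conversely, assume \eqref{pen} and let $\|t\|_1\le\delta$. Then
$\|A^t_w\|\le C\jsr(A)^{|w|}e^{|w|\,q\cdot t}$ for all $w$, so
$P(t)\le P(0)+q\cdot t$. Applying this to $-t$ and using convexity, we also
get $P(t)\ge2P(0)-P(-t)\ge P(0)+q\cdot t$.
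\end{proof}

\begin{Lem}\label{balanced}
Let $A$ be irreducible and locked at $q$. There is a constant $C'$ such that
$\|\nu(w)-|w|q\|_\infty\le C'$ for every word $w$ whose cylinder has
positive mass for some maximizing measure.
\end{Lem}

\begin{proof}
Work with the operator norm of Theorem~\ref{wirth}(a), which only changes
the constant $C$ in \eqref{pen}. Then $\|A_w\|\le\jsr(A)^{|w|}$ for all $w$.
If $\mu$ is maximizing, then for every $n$
\[
\log\jsr(A)=L(A,\mu)
\le\frac1n\int\log\|A_{x_1\dots x_n}\|\,d\mu(x)\le\log\jsr(A).
\]
Hence $\|A_w\|=\jsr(A)^{|w|}$ whenever $\mu[w]>0$. Now \eqref{pen} gives the
claim with $C'=\delta^{-1}\log C$.
\end{proof}

\begin{Lem}\label{cyclic}
Let $A$ be irreducible and locked. Then no infinite totally minimal subshift
carries a maximizing measure of $A$.
\end{Lem}

\begin{proof}
Let $A$ be locked at $q$, and let $X$ be an infinite minimal subshift
carrying a maximizing measure $\mu$. Then $X$ is the support of $\mu$, and
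$\varphi(\mu)=q$ by Lemma~\ref{subdiff}. Since $X$ is not a fixed point,
some coordinate $q_i$ lies strictly between $0$ and $1$. Write $q_i=a/b$
with $a,b\in\N$.

By Lemma~\ref{balanced}, the Birkhoff sums of the continuous function
$\mathbf 1_{[i]}-q_i$ are bounded on $X$. The Gottschalk--Hedlund theorem
\cite{GH} says that a continuous function with bounded Birkhoff sums over a
compact minimal system is a continuous coboundary. So
$\mathbf 1_{[i]}-q_i=u\circ T-u$ for some continuous $u:X\to\R$. The
function $h=e^{2\pi\sqrt{-1}\,u}$ satisfies
\[
h\circ T=e^{-2\pi\sqrt{-1}\,a/b}\,h .
\]
Thus $h$ is continuous, non-constant and invariant under $T^b$. Therefore
$T^b$ is not minimal on $X$.
\end{proof}

\section{Conclusion and proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $E$ be the set of points which have no neighbourhood on which $P$ is
affine with rational gradient. It is closed. Since $\R^p$ is a countable
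union of cubes, it is enough to bound the dimension of $E\cap Q$ for a
closed cube $Q$.

Apply Proposition~\ref{dim} with $m=0$; recall that $P$ is Lipschitz by
\eqref{sup}. Outside a set $Z$ of dimension at most $p-1$, each point of $Q$
belongs to one of the countably many sets
\[
K_q=\{t\in Q:g_q(t)=0\},\qquad q\in S.
\]
The set $K_q$ is compact and convex, because $g_q$ is convex and
non-negative. On $K_q$ we have $P(t)=\beta(q)+q\cdot t$, so the interior of
$K_q$ in $\R^p$ does not meet $E$. Hence
\[
E\cap Q\subset Z\cup\bigcup_{q\in S}\partial K_q .
\]
The boundary of a compact convex subset of $\R^p$ has Hausdorff dimension at
most $p-1$. So the same bound holds for $E\cap Q$.
\end{proof}

For the remaining proofs, let $\UU\subset M_d(\K)^N$ be the set of tuples of
invertible matrices whose products span $M_d(\K)$. This set is Zariski open.
It is non-empty, since one can take for $A_1$ a diagonal matrix with
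distinct non-zero entries and for $A_2$ a cyclic permutation matrix. So the
complement of $\UU$ has Hausdorff dimension at most $D-1$. Every tuple in
$\UU$ is irreducible and has $\jsr>0$, and $\UU$ is invariant under
rescaling the matrices.

\begin{proof}[Proof of Theorem~\ref{thmA}]
The first assertion was deduced from Theorem~\ref{thmC} in the introduction.
For the second, take standard weights and put $m=D-N$. Using polar
coordinates for each matrix, cover $\UU$ by the images of the interiors of
countably many smooth charts
\[
Y\times Q\ni(y,t)\longmapsto B(y)^t\in\UU .
\]
Here $Y\subset\R^m$ and $Q\subset\R^N$ are closed cubes, and $B(y)$ ranges
over a piece of the product of the $N$ unit spheres. By
Theorem~\ref{wirth}(b), the function $P(y,t)$ is Lipschitz on $Y\times Q$.
Proposition~\ref{dim} therefore applies, and its exceptional set $Z$ has
dimension at most $m+N-1=D-1$. The same is true of the image of $Z$.

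Let $(y,t)\notin Z$ with $t$ in the interior of $Q$, and choose $q\in S$
with $g_q(y,t)=0$. The convex function $s\mapsto P(y,s)-q\cdot s$ has a
local minimum at $t$, hence a global one. So $q$ is a subgradient of
$P(y,\cdot)$ at $t$. By Lemma~\ref{subdiff}, applied to the tuple $B(y)^t$,
the rational vector $q$ is an extremal frequency vector of this tuple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Almost every tuple lies in $\UU$ and is locked, by Theorem~\ref{thmA}.
Proposition~\ref{penalty} gives \eqref{pen}. If
$\|A_{x_1\dots x_n}\|^{1/n}\to\jsr(A)$, then \eqref{pen} forces
$\|\nu(x_1\dots x_n)-nq\|_\infty=o(n)$, so $x$ has letter frequencies $q$.
The last assertion is Lemma~\ref{cyclic}.
\end{proof}

\end{document}
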